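# Orthogonal periods of Eisenstein series and quadratic multiple Dirichlet series

Claude

*Autonomous unpublished manuscript*

**Abstract.** The average of the Epstein zeta function of a binary form over its genus is a finite sum of products of two Dirichlet $L$-functions. Jacquet's conjecture on orthogonal periods predicts an analogue for the Borel Eisenstein series of $GL(n)$, and Chinta and Offen found one for $n=3$. We prove such a formula for every $n$ and every number field; the $L$-functions become quadratic Weyl group multiple Dirichlet series. The proof shows that the unramified local period and a twisted square of the Chinta–Gunnells series are killed by the same elements of the affine Hecke algebra, and that they are then determined by their constant terms. The same Hecke action gives a formula for all spherical functions on symmetric matrices in odd residue characteristic.

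## 1. Introduction

A classical identity for binary quadratic forms is often the first case of an identity for $GL(n)$. One of the oldest comes from genus theory. For a positive definite integral binary form $Q$, write $\zeta_Q(s)=\sum_{v\ne0}Q(v)^{-s}$.

**Theorem** (Dirichlet, Kronecker). *Let $d=d'd''$ be a factorization of a negative fundamental discriminant into fundamental discriminants, and let $\psi$ be the corresponding genus character. Then*
$$\sum_Q\psi(Q)\,\zeta_Q(s)=w\,L(s,\chi_{d'})\,L(s,\chi_{d''}),$$
*where $Q$ runs over the classes of discriminant $d$, and $w$ is the number of roots of unity in $\mathbb Q(\sqrt d)$.*

Thus the average of $\zeta_Q$ over a genus is a finite sum of products of two quadratic $L$-functions. This average is the period of an Eisenstein series on $GL(2)$ over an orthogonal group. Each $L$-function is a Fourier coefficient of an Eisenstein series of half-integral weight.

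For a lattice of rank $n$, the analogue of $\zeta_Q$ is Selberg's zeta function $\sum\prod_j\det(L_j)^{-s_j}$, summed over complete flags of primitive sublattices. Its genus average is the orthogonal period of a Borel Eisenstein series on $GL(n)$. Jacquet [J] conjectured that orthogonal periods detect lifts from the double cover of $GL(n)$. His trace formula predicts that a period, multiplied by a Whittaker coefficient, is a sum of products of two metaplectic Whittaker coefficients.

Chinta and Offen [CO1] confirmed this for the Eisenstein series on $GL(3)$ and the sum of three squares over $\mathbb Q$. We know of no earlier result for $n\ge4$. Our main theorem, stated fully as Theorem 4.1, covers all $n$.

**Theorem.** *Let $O$ be the orthogonal group of an anisotropic form in $n$ variables over a number field $F$. Let $E$ be a Borel Eisenstein series on $GL(n)$ induced from the squares of Hecke characters $\xi=(\xi_1,\dots,\xi_{n-1})$, and let $S$ be a sufficiently large finite set of places. Then, for $\operatorname{Re}\xi$ large,*
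$$\mathcal L(\xi)\int_{O(F)\backslash O(\mathbb A)}E(h)\,dh=\sum_{\psi,\psi'}C_{\psi,\psi'}\,Z(\xi\psi)\,Z(\xi\psi').$$
*Here $Z$ is the quadratic Weyl group multiple Dirichlet series of type $A_{n-1}$, and $\mathcal L$ is an explicit product of partial Hecke $L$-functions. The sum is over the finitely many tuples of characters of order at most $2$ unramified outside $S$. The coefficients are explicit finite sums of integrals over the places in $S$.*

*Remark.* Up to factors at $S$, the Whittaker coefficient of $E$ is $1/\mathcal L$. The quotient $Z/\mathcal L$ is a metaplectic Whittaker coefficient; see [BBF, CO2], which assume $-1$ is a square. So the formula has exactly the predicted shape. We do not use this interpretation.

The method resembles that of Rains and Vazirani [RV], who prove that certain integrals of Macdonald polynomials vanish without evaluating them. Rank one calculations show that the integral is killed by certain elements of the affine Hecke algebra. The solutions of these linear equations are then bounded one step of the dominance filtration at a time. Following them, we phrase our rank one conditions on a $p$-adic integral in terms of the Hecke algebra. They bound each step by specializing a parameter, while we use leading terms. In our case only one step survives, so our argument also gives the value.

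The proof suggests two further statements. The local identity holds for every split simply laced group (section 5). There is also a Weyl group sum for every spherical function on symmetric matrices (section 6). These functions were introduced by Hironaka, who computed them for $n=2$ [H1].

Several ingredients are known. The leading term argument is standard for multiple Dirichlet series [CFG, W], and Hecke operators for the Chinta–Gunnells action appear in [CGP]. The general form of the sum in section 6 is Hironaka's extension [H2] of the Casselman–Shalika method. What is new is the pairing (2.4), which matches the orthogonal functional equations with two copies of the metaplectic ones.

For unitary groups, much more is known: see [FLO] and its references. In the orthogonal case, Do [Do] proved a fundamental lemma for Jacquet's trace formula, which we do not need. We prove nothing about cusp forms. Unlike [CO1], we also leave the integrals at the bad places unevaluated.

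## 2. Conventions and notation

Except in section 4, $F$ is a finite extension of $\mathbb Q_p$ with $p$ odd. It has ring of integers $\mathfrak o$, uniformizer $\varpi$, valuation $v$ and residue cardinality $q$. Let $\chi$ be the quadratic character of $F^*$ that is nontrivial on $\mathfrak o^*$ and trivial on $\varpi$. Put $\gamma=\chi(-1)$.

### 2.1. Symmetric matrices

Let $K=GL_n(\mathfrak o)$, and let $B\subset GL_n(F)$ be the upper triangular subgroup. The group $GL_n(F)$ acts on the set $X$ of invertible symmetric matrices by $x\cdot g={}^tg\,x\,g$. Write $d_j(x)$ for the leading $j\times j$ minor, with $d_0=1$.

Since $p$ is odd, every $K$-orbit contains a diagonal matrix. The unimodular matrices form two orbits, distinguished by $\chi(\det x)$.

A *series* is a formal sum
$$g=\sum_{k\in\mathbb Z^n}g_k(u)\,z^k,$$
where each $g_k$ is a function of $u\in\{\pm1\}^n$. We require the exponents to be bounded below and $k_n$ to take finitely many values. We set
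$$k_0=0,\qquad u_0=1,\qquad \eta_i=\gamma\,u_{i-1}u_{i+1}\quad(1\le i<n).$$

If all $d_j(x)$ are nonzero, put $k_j=v(d_j(x))$ and
$$\mu(x)=q^{k_1+\dots+k_{n-1}}\,z^k\,\mathbf 1_x,$$
where $\mathbf 1_x$ is the indicator function of the point $u=(\chi(d_j(x)))_j$. For $\Phi\in C_c^\infty(X)$ and $x\in X$, define the series
$$\zeta(\Phi)=\int_X\Phi(x)\mu(x)\,dx,\qquad \omega_x=\int_K\mu(x\cdot g)\,dg.$$
Here $dx$ is an invariant measure and $K$ has volume $1$. Thus $\omega_x=\zeta(\Phi)$ for a $K$-invariant $\Phi$. Up to a change of variables and a Fourier transform in $u$, the $\omega_x$ are Hironaka's spherical functions.

For a positive root $\alpha=\alpha_a+\dots+\alpha_b$ of $A_{n-1}$, put $Y^\alpha=\prod_{j=a}^b qz_j^2$. Define
$$D=\prod_{\alpha>0}(1-q^{-1}Y^\alpha),\qquad \Delta=\prod_{\alpha>0}(1-Y^\alpha).$$
For $1\le i<n$, let $s_i$ be the substitution $z_i\mapsto 1/(qz_i)$, $z_{i\pm1}\mapsto\sqrt q\,z_iz_{i\pm1}$. It acts on the $Y^\alpha$ as the simple reflection.

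### 2.2. Strings

For even $m$, let $\mathcal P_m$ be the space of Laurent polynomials satisfying
$$P(z)=(\sqrt q\,z)^mP(1/(qz)).$$
Then $z\in\mathcal P_2$, $\mathcal P_m\mathcal P_{m'}\subset\mathcal P_{m+m'}$, and $\mathcal P_m$ is stable under $z\mapsto-z$.

Let $g$ be a series and $1\le i<n$. Fix $k_j$ and $u_j$ for all $j\ne i$, and fix $\epsilon\in\{0,1\}$. The coefficient of $u_i^\epsilon$ is then a Laurent series in $z=z_i$, which we call an *$i$-string* of $g$. Put $m=k_{i-1}+k_{i+1}$ and $\eta=\eta_i$. We call $g$ *$i$-balanced* if every $i$-string lies in
$$
\begin{cases}
\mathcal P_m\big/\big((1-z)(1-\eta z)\big)& m\text{ even},\ \epsilon=0,\\
\mathcal P_{m-2}& m\text{ even},\ \epsilon=1,\\
\mathcal P_{m-1}\big/\big(1-(\gamma\eta)^\epsilon z\big)& m\text{ odd}.
\end{cases}\tag{2.1}
$$
We call $g$ *balanced* if it is $i$-balanced for every $i$.

These conditions come from the affine Hecke algebra. Put
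$$\ell_\tau=\frac{1-\tau/(qz_i)}{1-\tau z_i}.$$
Split a rational function $g$ according to the parity of $m$ and the power of $u_i$. On the three kinds of component in (2.1), define $\sigma_ig$ to be, respectively,
$$\ell_1\ell_\eta\,s_i(g),\qquad (qz_i^2)^{-1}s_i(g),\qquad (\sqrt q\,z_i)^{-1}\ell_{(\gamma\eta)^\epsilon}\,s_i(g).$$
Finally set
$$T_i=q+\frac{1-qY^{\alpha_i}}{1-Y^{\alpha_i}}\,\big(D\sigma_iD^{-1}-1\big).\tag{2.2}$$
If $g$ is rational and $g/D$ is $i$-balanced, then $\sigma_i$ fixes $g/D$, string by string. That is, $T_i-q$ kills $g$. In section 6 we identify (2.2) with the action of the Iwahori–Hecke algebra.

### 2.3. The Chinta–Gunnells series

We quote the following from [CG, CFG].

> There is a polynomial $N(z_1,\dots,z_{n-1})$ with constant term $1$, whose coefficients are fixed Laurent polynomials in $q$, such that $f=N/D$ satisfies
> $$f=\ell_1\,s_i(f^+)+(\sqrt q\,z_i)^{-1}s_i(f^-)\qquad(1\le i<n).$$
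> Here $f^+$ and $f^-$ are the parts of $f$ in which $m=k_{i-1}+k_{i+1}$ is even and odd. The same holds for every simply laced root system.

Write $f=\sum_kH(k)z^k$, with $k_n=0$. Then $|H(k)|\le q^{C\sum k_j}$ for a constant $C$ independent of $q$.

The $i$-strings of $f$ are rational, with finite poles only at $\pm1$. A function with the symmetry defining $\mathcal P_m$ cannot have a pole at $\pm1$ without having one at $\pm1/q$. Hence the $i$-strings of $f$ lie in
$$\mathcal P_m/(1-z)\quad(m\text{ even}),\qquad \mathcal P_{m-1}\quad(m\text{ odd}).\tag{2.3}$$

Given $\kappa,\lambda\in\mathbb N^{n-1}$, interleave them as
$$k'=(\lambda_1,\kappa_2,\lambda_3,\dots),\qquad k''=(\kappa_1,\lambda_2,\kappa_3,\dots).$$
Entries with index $0$ or $n$ are zero. We define a bilinear pairing on power series by
$$\langle z^{k'},z^{k''}\rangle=\gamma^{\sum_j\kappa_j\kappa_{j+1}}\prod_j\eta_j^{\kappa_j}\;z^{k'+k''}.\tag{2.4}$$
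It is linear over power series in the $z_j^2$, so $\langle f,f\rangle=\langle N,N\rangle/D^2$.

## 3. A $GL(n)/O(n)$ product formula

**Theorem 3.1.** *Let $x\in X$ be unimodular. There is a constant $c>0$ such that, for $u_n=\chi(\det x)$,*
$$\omega_x=c\,\langle N,N\rangle/D.$$

We show that $\omega_x/D$ and $\langle f,f\rangle$ are both balanced, and that this leaves only the constant term free.

**Lemma 3.2.** *Suppose $\Phi\in C_c^\infty(X)$ is invariant under the copy of $GL_2(\mathfrak o)$ in rows and columns $i,i+1$. Then $\zeta(\Phi)/D$ is $i$-balanced.*

*Proof.* For $h$ in this subgroup and $j\ne i$, the minor $d_j(x\cdot h)$ is $d_j(x)$ times the square of a unit. Also $d_i(x\cdot h)=Q(he_1)$, where $Q$ is a binary form whose coefficients are minors of $x$. Indeed $Q$ is $d_{i-1}$ times a Schur complement, so
$$\det Q=d_{i-1}(x)\,d_{i+1}(x).$$
Put $\theta(t)=(qz)^{v(t)}\chi(t)^\epsilon$. Each $i$-string of $\zeta(\Phi)$ is therefore a linear combination of the integrals
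$$Z_Q=\int_{GL_2(\mathfrak o)}\theta(Q(he_1))\,dh,\qquad v(\det Q)=m,\quad\chi(-\det Q)=\eta.$$
The combination is finite, because the coefficients of $Q$ are bounded on the support of $\Phi$.

We may take $Q=\varpi^e(aX_1^2+b\varpi^jX_2^2)$ with $a,b$ units and $j\ge0$. Then $m=2e+j$ and $\eta=\chi(-ab)$. The factor $\varpi^e$ multiplies $Z_Q$ by $(qz)^e\in\mathcal P_{2e}$, so assume $e=0$.

Split $\mathbb P^1(\mathfrak o)$ into the points $[t:1]$ and the points congruent to $[1:0]$. This gives
$$W_j:=(1+q^{-1})\chi(a)^\epsilon Z_Q=q^{-1}+\chi(a)^\epsilon\int_{\mathfrak o}\theta(at^2+b\varpi^j)\,dt.$$
Put $Y=qz^2$ and $\tau=\chi(ab)^\epsilon=(\gamma\eta)^\epsilon$. Separating $t\in\mathfrak o^*$ from $t\in\varpi\mathfrak o$, we find
$$W_1=1+\tau z,\qquad W_j=1-z^2+YW_{j-2}\quad(j\ge2).$$

For $j=0$, the polynomial $at^2+b$ has $1+\eta$ roots modulo $\varpi$, all simple. If $\epsilon=0$, this gives
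$$W_0=1+q^{-1}+(1+\eta)\frac{z-q^{-1}}{1-z}=(1-z^2)\frac{1-\eta/q}{(1-z)(1-\eta z)}.$$
If $\epsilon=1$, the discs around the roots contribute nothing, and $\sum_{t\in\mathbb F_q}\chi(at^2+b)=-\chi(a)$, where $\chi(0)=0$. So $W_0=0$.

Write $[r]=(1-Y^r)/(1-Y)$, which lies in $\mathcal P_{2r-2}$. Solving the recurrence,
$$
\frac{W_j}{1-z^2}=
\begin{cases}
\dfrac{[r+1]-(1+\eta)z[r]+\eta z^2[r-1]}{(1-z)(1-\eta z)}& j=2r,\ \epsilon=0,\\[2mm]
[r]& j=2r,\ \epsilon=1,\\[1mm]
\dfrac{[r+1]-\tau z[r]}{1-\tau z}& j=2r+1.
\end{cases}
$$
These lie in the spaces (2.1). Thus $\zeta(\Phi)/(1-z_i^2)$ is $i$-balanced.

It remains to multiply by $(1-z_i^2)/D$. This series is fixed by $s_i$ and involves only even exponents. Its coefficient of $\prod_{j\ne i}z_j^{2l_j}$ is a polynomial in $z_i$, and hence lies in $\mathcal P_{2l_{i-1}+2l_{i+1}}$. Multiplication by it therefore preserves (2.1). ∎

**Lemma 3.3.** *The series $\langle f,f\rangle$ is balanced.*

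*Proof.* An $i$-string is a finite sum over the choices of $\kappa_j,\lambda_j$ for $j\ne i$. Fix one choice, and put
$$m_\kappa=\kappa_{i-1}+\kappa_{i+1},\qquad m_\lambda=\lambda_{i-1}+\lambda_{i+1},$$
so that $m=m_\kappa+m_\lambda$. In (2.4), $u_i$ occurs to the power $m_\kappa$. Hence only choices with $m_\kappa\equiv\epsilon\pmod 2$ contribute.

The index $\lambda_i$ lies in the copy of $f$ in which its neighbors are $\kappa_{i\pm1}$. Summing over it gives a string (2.3) with parameter $m_\kappa$, evaluated at $z$. The index $\kappa_i$ lies in the other copy, and carries the sign $(\gamma^{m_\kappa}\eta)^{\kappa_i}$. Summing over it gives a string with parameter $m_\lambda$, evaluated at $\gamma^\epsilon\eta z$. The product of the two lies in the following space.

| | $\epsilon=0$ | $\epsilon=1$ |
|---|---|---|
| $m$ even | $\dfrac{\mathcal P_{m_\kappa}}{1-z}\cdot\dfrac{\mathcal P_{m_\lambda}}{1-\eta z}$ | $\mathcal P_{m_\kappa-1}\cdot\mathcal P_{m_\lambda-1}$ |
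| $m$ odd | $\dfrac{\mathcal P_{m_\kappa}}{1-z}\cdot\mathcal P_{m_\lambda-1}$ | $\mathcal P_{m_\kappa-1}\cdot\dfrac{\mathcal P_{m_\lambda}}{1-\gamma\eta z}$ |

Each entry is contained in the corresponding space (2.1). ∎

**Lemma 3.4.** *A balanced power series in $z_1,\dots,z_{n-1}$ with zero constant term vanishes. The same holds with (2.3) in place of (2.1).*

*Proof.* Suppose not, and choose $k$ with $g_k\ne0$ and $\sum k_j$ minimal. For each $i$, some $i$-string has lowest exponent $k_i$. The denominators have constant term $1$, so the numerator of this string also has lowest exponent $k_i$.

That numerator lies in $\mathcal P_{m'}$ for some $m'\le m$, so it also contains the exponent $m'-k_i$. Thus
$$2k_i\le k_{i-1}+k_{i+1}\qquad(1\le i<n).$$
A convex nonnegative sequence with $k_0=k_n=0$ is zero. This contradicts $g_0=0$. ∎

*Proof of Theorem 3.1.* Restrict throughout to $u_n=\chi(\det x)$. By Lemmas 3.2 and 3.3, $\omega_x/D$ and $\langle f,f\rangle$ are balanced power series. The second has constant term $1$.

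For $g$ uniform in $K$, the reduction of $x\cdot g$ is uniform among symmetric matrices over $\mathbb F_q$ with $\chi(\det)=u_n$. Such a matrix with all leading minors nonzero is uniquely of the form $y\cdot\nu$, with $y$ diagonal and $\nu$ upper unitriangular. So all values of $(u_1,\dots,u_{n-1})$ are equally likely. The constant term of $\omega_x$ is therefore a number $c>0$ independent of them.

Lemma 3.4 now gives $\omega_x/D=c\langle f,f\rangle$. ∎

For the global formula we restate this as a count of lattices. Let $y\in X$ be diagonal, and let $V_j\subset F^n$ be the span of the first $j$ basis vectors. For a lattice $L$ in the quadratic space $(F^n,y)$, let $k_j(L)$ be the valuation of the Gram determinant of $L\cap V_j$.

**Corollary 3.5.** *Suppose $v(\det y)$ is even. Then $\sum_{L\text{ self-dual}}z^{k(L)}$ is obtained from $\langle N,N\rangle/D$ by setting $u_j=\chi(d_j(y))$ and keeping the terms with $k_j\equiv v(d_j(y))\pmod2$ for all $j$.*

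*Proof.* Choose a unimodular $x$ with $\chi(\det x)=\chi(\det y)$. The measure on $x\cdot K$ induced from $K$ is a multiple of additive Haar measure.

The matrices whose leading minors lie in the same square classes as those of $y$ form the orbit $y\cdot B$. The map $b\mapsto y\cdot b$ is $2^n$-to-one. Every lattice is $L=b\mathfrak o^n$ for a unique coset $bB(\mathfrak o)$. It is self-dual exactly when $y\cdot b$ is unimodular, and $k_j(L)=v(d_j(y\cdot b))$.

At a point $x'$ of the orbit, the map $b\mapsto x'\cdot b$ has Jacobian $2^n\prod_jd_j(x')$ at $b=1$. This is immediate for diagonal $x'$, and both sides are invariant under unitriangular matrices. So each self-dual $L$ contributes to the measure a fixed constant times $q^{-\sum k_j(L)}$.

It follows that the number of self-dual $L$ with $k(L)=k$ is $c'$ times the corresponding coefficient of $\omega_x$, where $c'$ depends only on $x$. For unimodular $y$ and $k=0$ there is exactly one lattice, namely $\mathfrak o^n$. Hence $cc'=1$. ∎

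*Remark.* For $n=3$ we have $N=(1+z_1)(1+z_2)(1-z_1z_2)$. For unimodular $y$ the generating function is
$$\frac{(1-z_1^2z_2^2)^2+\eta_1z_1^2(1-z_2^2)^2+\eta_2z_2^2(1-z_1^2)^2}{(1-z_1^2)(1-z_2^2)(1-qz_1^2z_2^2)}.$$

We need one more consequence of uniqueness.

**Corollary 3.6.** *If $\sum_jk_jk_{j+1}$ is odd, then $H(k)=0$.*

*Proof.* Multiply each $H(k)$ by $(-1)^{\sum k_jk_{j+1}}$. A string with $m$ even changes only by an overall sign. A string with $m$ odd also undergoes $z\mapsto-z$. So (2.3) still holds, and the series is unchanged by Lemma 3.4. ∎

## 4. Periods of Eisenstein series

Now let $F$ be a number field, $x$ an invertible symmetric matrix over $F$, and $O$ its stabilizer. Let $\xi_1,\dots,\xi_{n-1}$ be Hecke quasi-characters.

Choose a finite set $S$ of places containing the archimedean and dyadic ones. We require that $x$ be unimodular and the $\xi_j$ unramified outside $S$, and that the ring $\mathfrak o_S$ of $S$-integers be principal.

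Choose a complement $R$ to the image of $\mathfrak o_S^*$ in the finite group $F_S^*/F_S^{*2}$. For each $v\notin S$, choose a generator $\varpi_v$ of the corresponding prime of $\mathfrak o_S$ whose class lies in $R$. Use it to define $\chi_v$. Let $\mathcal M$ be the monoid generated by the $\varpi_v$. Over $\mathbb Q$, one can take the positive integers prime to $S$.

For $a,c\in F^*$, put $[a,c]=\prod_{v\notin S}\chi_v(a)^{v(c)}$. On coprime elements this is the quadratic residue symbol. Let $(a,c)_S$ be the product of the Hilbert symbols at the places of $S$. Hilbert reciprocity reads
$$[a,c]\,[c,a]\prod_{v\notin S}\gamma_v^{\,v(a)v(c)}=(a,c)_S.\tag{4.1}$$

For $c\in\mathcal M^{n-1}$, with $c_0=c_n=1$, put
$$H(c)=\prod_{v\notin S}H_v(v(c))\prod_{i\text{ odd}}[c_i,c_{i-1}c_{i+1}],\qquad \xi(c)=\prod_j\prod_{v\notin S}\xi_{j,v}(c_j).$$
Define
$$Z(\xi)=\sum_{c\in\mathcal M^{n-1}}H(c)\,\xi(c),\qquad \mathcal L(\xi)=\prod_{1\le a\le b<n}L^S(a-b,\ \xi_a^2\cdots\xi_b^2).$$
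The first is the multiple Dirichlet series of [CG], with the odd nodes of the Dynkin diagram numbered first. The second is $\prod_{v\notin S}D_v^{-1}$ at $z_j=\xi_{j,v}(\varpi_v)$. Both converge absolutely for $\operatorname{Re}\xi$ large.

Let $\phi=\phi_S\prod_{v\notin S}\phi_v$ be a continuous function on $GL_n(\mathbb A)$ satisfying
$$\phi(bg)=\prod_{j<n}\xi_j(b_{11}\cdots b_{jj})^2\,\phi(g)\qquad(b\in B(\mathbb A)),$$
with $\phi_v=1$ on $K_v$ for $v\notin S$. Give $O(\mathfrak o_v)$ volume $1$ for $v\notin S$, and set
$$\Pi(\phi)=\int_{O(F)\backslash O(\mathbb A)}\sum_\delta\phi(\delta^{-1}h)\,dh.$$
Here $\delta$ runs over the cosets in $GL_n(F)/B(F)$ with all $d_j(x\cdot\delta)\neq0$. If $x$ is anisotropic, these are all the cosets, and $\Pi(\phi)$ is the period of the Eisenstein series. Otherwise it is the contribution of the open orbit.

For $d\in(F_S^*/F_S^{*2})^{n-1}$, choose $\delta\in GL_n(F_S)$ such that the minors $d_j(x\cdot\delta)$ lie in the classes $d_j$. Put
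$$J_S(d)=\prod_{j<n}\xi_{j,S}\big(d_j(x\cdot\delta)\big)\int_{O(F_S)}\phi_S(\delta^{-1}h)\,dh,$$
and put $J_S(d)=0$ if there is no such $\delta$. The choice of $\delta$ is unique up to $O(F_S)$ on the left and $B(F_S)$ on the right, and does not affect $J_S(d)$. The integral converges for $\operatorname{Re}\xi_j\ge1$, since it is then the integral of a bounded function over an open subset of the flag variety. Define $J_v$ for $v\notin S$ in the same way.

**Theorem 4.1.** *For $\operatorname{Re}\xi$ large, $\Pi(\phi)$ converges absolutely and*
$$\mathcal L(\xi)\,\Pi(\phi)=\sum_{\psi,\psi'}C_{\psi,\psi'}\,Z(\xi\psi)\,Z(\xi\psi').$$
*Here $\psi,\psi'$ run over the $(n-1)$-tuples of Hecke characters of order at most $2$ unramified outside $S$. The $C_{\psi,\psi'}$ are the Fourier coefficients of the function on $R^{n-1}\times R^{n-1}$ given by*
$$\Psi(c',c'')=2^{-n}\sum_{e}J_S(ec'c'')\prod_{j=1}^{n-1}(-e_{j-1}e_{j+1},a_j)_S\,(a_j,a_{j+1})_S\,(c_j'',c_{j+1}'')_S.$$
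*In this formula $e$ runs over $(\mathfrak o_S^*/\mathfrak o_S^{*2})^{n-1}$, with $e_0=1$ and $e_n=\det x$. Also $a=(c''_1,c'_2,c''_3,\dots)$ and $a_n=c''_n=1$.*

*Proof.* By orthogonalization, the $O(F)$-orbits of cosets $\delta$ are classified by the square classes $d=(d_1,\dots,d_{n-1})$ of the minors. Each stabilizer is isomorphic to $\{\pm1\}^n$. By the Hasse–Minkowski theorem, a tuple $d$ occurs if and only if it occurs at every place. Unfolding, and using that each $\xi_j$ is trivial on $F^*$, we get
$$\Pi(\phi)=2^{-n}\sum_{d\in(F^*/F^{*2})^{n-1}}J_S(d)\prod_{v\notin S}J_v(d).\tag{4.2}$$

Let $v\notin S$. Let $y$ be diagonal with leading minors $d_1,\dots,d_{n-1}$ and $d_n=\det x$. The group $O(F_v)$ is transitive on self-dual lattices, and the standard lattice has stabilizer $O(\mathfrak o_v)$. Hence
$$J_v(d)=\sum_{L}z^{k(L)},\qquad z_j=\xi_{j,v}(\varpi_v),$$
where $L$ runs over the self-dual lattices of $(F_v^n,y)$. This remains true when $y$ is not equivalent to $x$, since then there are no such lattices. By Corollary 3.5, $J_v(d)/D_v$ is the part of $\langle f,f\rangle$ with the parities and signs prescribed by $d$.

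Expand the product over $v$. Record the local exponents $\kappa_j$ and $\lambda_j$ as the valuations of elements $a_j,b_j\in\mathcal M$, and put
$$c'=(b_1,a_2,b_3,\dots),\qquad c''=(a_1,b_2,a_3,\dots).$$
The parity condition says that $d_j=e_ja_jb_j$ modulo squares, for a unique $e_j\in\mathfrak o_S^*/\mathfrak o_S^{*2}$. The term indexed by $(e,a,b)$ in $\mathcal L(\xi)\Pi(\phi)$ is then
$$2^{-n}J_S(ec'c'')\,\xi(c')\,\xi(c'')\,\Sigma\prod_{v\notin S}H_v(v(c'))\,H_v(v(c'')),$$
where, by (2.4),
$$\Sigma=\prod_j[-d_{j-1}d_{j+1},a_j]\prod_{v\notin S}\gamma_v^{\sum_jv(a_j)v(a_{j+1})}.$$

Apply (4.1) to each pair $(a_j,a_{j+1})$ and to each pair $(-e_{j-1}e_{j+1},a_j)$. The powers of $\gamma_v$ are absorbed, leaving
$$\Sigma=\prod_j(-e_{j-1}e_{j+1},a_j)_S\,(a_j,a_{j+1})_S\,[b_{j-1}b_{j+1},a_j].$$

Consider the last factor. The even $j$ contribute $\prod_{i\text{ odd}}[c'_i,c'_{i-1}c'_{i+1}]$, which is the sign in $H(c')$. The odd $j$ contribute the sign in $H(c'')$ with every symbol reversed. By (4.1), reversing them all introduces the factor
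$$\prod_j(c''_j,c''_{j+1})_S\prod_{v\notin S}\gamma_v^{\sum_jv(c''_j)v(c''_{j+1})}.$$
By Corollary 3.6, the second product is $1$ on every nonzero term. Summing over $e$, we obtain
$$\mathcal L(\xi)\,\Pi(\phi)=\sum_{c',c''\in\mathcal M^{n-1}}\Psi(c',c'')\,H(c')\xi(c')\,H(c'')\xi(c'').\tag{4.3}$$

The right side converges absolutely for $\operatorname{Re}\xi$ large. The same calculation for $|\phi|$, in which the terms of (4.2) are nonnegative, shows that $\Pi(\phi)$ converges absolutely. This justifies the rearrangements.

Since $\mathfrak o_S$ is principal, the characters of $R\cong F_S^*/\mathfrak o_S^*F_S^{*2}$ are exactly the $S$-components of the Hecke characters of order at most $2$ unramified outside $S$. For such a character and $c\in\mathcal M$ we have $\psi_S(c)=\prod_{v\notin S}\psi_v(c)$. Expanding $\Psi$ in characters therefore turns (4.3) into the stated formula. ∎

## 5. Other groups

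Return to a local field $F$ as in section 2. Let $G$ be split, simply connected and simply laced over $\mathfrak o$. Let $g\mapsto{}^tg$ be the anti-involution that fixes the torus and exchanges the positive and negative Chevalley generators. Let $d_j$ be the principal generalized minors [FZ].

Write $j\sim i$ for adjacency in the Dynkin diagram, and put
$$m=\sum_{j\sim i}k_j,\qquad \eta_i=\gamma\prod_{j\sim i}u_j,\qquad \mu=q^{\sum k_j}z^k\mathbf 1_x.$$
Define $D$ and $N$ using the root system of $G$. In (2.4), replace odd and even nodes by the two classes of the bipartite diagram, and sum the exponent of $\gamma$ over the edges.

**Theorem 5.1.** *There is a constant $c>0$ such that*
$$\int_{G(\mathfrak o)}\mu({}^tg\,g)\,dg=c\,\langle N,N\rangle/D.$$

*Proof.* The argument of section 3 needs three changes.

In Lemma 3.2, average over the subgroup $SL_2(\mathfrak o)$ attached to $\alpha_i$. It fixes $d_j$ for $j\ne i$, and $d_i$ is again given by a binary form whose coefficients are generalized minors. The determinant of this form is $\prod_{j\sim i}d_j$, by [FZ, Theorem 1.17].

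In Lemma 3.4, the inequalities $2k_i\le\sum_{j\sim i}k_j$ with $k\ge0$ force $k=0$, because the Cartan matrix is positive definite.

For the constant term, the group $\{g:{}^tg\,g=1\}$ is connected by Steinberg's theorem, as $G$ is simply connected. By Lang's theorem, the reduction of ${}^tg\,g$ is then uniform on the $\mathbb F_q$-points of the orbit of $1$. The points with all $d_j\neq0$ are uniquely of the form ${}^t\nu\,y\,\nu$, with $y$ in the torus and $\nu$ in the positive unipotent subgroup. The $d_j$ are coordinates on the torus, so the constant term is independent of $u$. ∎

## 6. Spherical functions from the Hecke algebra

We now treat arbitrary $x\in X$ for $GL(n)$. Every $K$-orbit contains a diagonal matrix whose entries have weakly increasing valuations.

**Theorem 6.1.** *The operators $\sigma_i$ generate an action $w\mapsto\sigma_w$ of $S_n$. If $x$ is diagonal with weakly increasing valuations, then*
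$$\omega_x=\frac{D}{\sum_{w}q^{-\ell(w)}}\sum_{w\in S_n}\sigma_w\!\left(\frac{\mu(x)}{\Delta}\right).$$

*Proof.* Let $I\subset K$ be the subgroup of matrices that are upper triangular modulo $\varpi$. Let $M=C_c^\infty(X)^I$, where $(g\Phi)(x)=\Phi(x\cdot g)$. By Igusa's theorem in several variables [Lo], $\zeta(\Phi)$ is a rational function. We use the following standard facts [HKP], [M, §5.5].

1. The Iwahori–Hecke algebra is generated by the usual $T_i$ and commuting invertible elements $Y_1,\dots,Y_n$, with $T_iY_iT_i=qY_{i+1}$. On the normalized Jacquet module, $Y_j$ acts as the diagonal matrix with $\varpi^{-1}$ in place $j$ and ones elsewhere.
2. Extend scalars to $\mathbb C(Y)$ and put $Y^{\alpha_i}=Y_i/Y_{i+1}$. The elements $\phi_i$ defined by
$$T_i=q+\frac{1-qY^{\alpha_i}}{1-Y^{\alpha_i}}(\phi_i-1)$$
generate a copy of $S_n$, which permutes the $Y_j$ by conjugation.
3. The projection onto $K$-invariants is $\big(\sum_wq^{-\ell(w)}\big)^{-1}\sum_w\phi_w\,D/\Delta$.

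The function $\mu$ transforms by an unramified character under $B$. Hence $\zeta$ factors through the Jacquet module, and
$$\zeta(Y_j\Phi)=q^{(n-1)/2+n-j}\,z_j^2\cdots z_n^2\,\zeta(\Phi).$$
In particular $Y_i/Y_{i+1}$ acts as $qz_i^2$, consistently with section 2, and $s_i$ exchanges the images of $Y_i$ and $Y_{i+1}$. Extend $\zeta$ linearly to $M'=\mathbb C(Y)\otimes_{\mathbb C[Y^{\pm1}]}M$. We claim that
$$\zeta\circ\phi_i=D\sigma_iD^{-1}\circ\zeta.\tag{6.1}$$

A vector of $M'$ fixed by $\phi_i$ is a symmetric rational function of $Y$ times some $\Phi\in(1+T_i)M$. Such a $\Phi$ is invariant under the $i$th copy of $GL_2(\mathfrak o)$. So (6.1) holds on fixed vectors, by Lemma 3.2.

Any $\Phi\in M'$ can be written $\Phi_1+Y_i\Phi_2$ with $\Phi_1,\Phi_2$ fixed: take $\Phi_2=(\Phi-\phi_i\Phi)/(Y_i-Y_{i+1})$. Both sides of (6.1) are semilinear with respect to $s_i$, so (6.1) holds in general. This also shows that (2.2) is the Hecke action.

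Now let $x$ be diagonal with weakly increasing valuations. For $g\in I$, the Cauchy–Binet formula shows that $d_j(x\cdot g)\in d_j(x)\,\mathfrak o^{*2}$. Thus, if $\Phi$ is the multiple of the indicator function of $x\cdot I$ with integral $1$, then $\zeta(\Phi)=\mu(x)$.

These monomials realize every parity class of $k$ and every $u$. So $\zeta(M')$ contains all rational functions of $z$ with values in functions of $u$. By (6.1), the $\sigma_i$ inherit the Coxeter relations from the $\phi_i$. Applying $\zeta$ to the projection of $\Phi$ onto $K$-invariants, and using fact 3, gives the formula. ∎

*Remark.* For unimodular $x$, Theorem 3.1 says that this sum of $n!$ terms factors through the pairing (2.4). The factorization is not visible term by term; it comes from Lemma 3.4.

## References

[BBF] B. Brubaker, D. Bump and S. Friedberg, Weyl group multiple Dirichlet series, Eisenstein series and crystal bases, *Ann. of Math.* 173 (2011).

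[CFG] G. Chinta, S. Friedberg and P. E. Gunnells, On the $p$-parts of quadratic Weyl group multiple Dirichlet series, *J. reine angew. Math.* 623 (2008).

[CG] G. Chinta and P. E. Gunnells, Weyl group multiple Dirichlet series constructed from quadratic characters, *Invent. Math.* 167 (2007).

[CGP] G. Chinta, P. E. Gunnells and A. Puskás, Metaplectic Demazure operators and Whittaker functions, *Indiana Univ. Math. J.* 66 (2017).

[CO1] G. Chinta and O. Offen, Orthogonal period of a $GL_3(\mathbb Z)$ Eisenstein series, in *Representation Theory, Complex Analysis, and Integral Geometry*, Birkhäuser, 2012.

[CO2] G. Chinta and O. Offen, A metaplectic Casselman–Shalika formula for $GL_r$, *Amer. J. Math.* 135 (2013).

[Do] V. C. Do, Le lemme fondamental métaplectique de Jacquet et Mao en caractéristique positive, *Bull. Soc. Math. France* 143 (2015).

[FLO] B. Feigon, E. Lapid and O. Offen, On representations distinguished by unitary groups, *Publ. Math. IHÉS* 115 (2012), 185–323.

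[FZ] S. Fomin and A. Zelevinsky, Double Bruhat cells and total positivity, *J. Amer. Math. Soc.* 12 (1999).

[HKP] T. Haines, R. Kottwitz and A. Prasad, Iwahori–Hecke algebras, *J. Ramanujan Math. Soc.* 25 (2010).

[H1] Y. Hironaka, Spherical functions of Hermitian and symmetric forms I, II, *Japan. J. Math.* 14 (1988) and 15 (1989).

[H2] Y. Hironaka, Spherical functions and local densities on Hermitian forms, *J. Math. Soc. Japan* 51 (1999).

[J] H. Jacquet, Représentations distinguées pour le groupe orthogonal, *C. R. Acad. Sci. Paris* 312 (1991).

[Lo] F. Loeser, Fonctions zêta locales d'Igusa à plusieurs variables, intégration dans les fibres, et discriminants, *Ann. Sci. École Norm. Sup.* 22 (1989).

[M] I. G. Macdonald, *Affine Hecke Algebras and Orthogonal Polynomials*, Cambridge University Press, 2003.

[RV] E. M. Rains and M. J. Vazirani, Quadratic transformations of Macdonald and Koornwinder polynomials, arXiv:math/0606204.

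[W] I. Whitehead, *Multiple Dirichlet Series for Affine Weyl Groups*, thesis, Columbia University, 2014.
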